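\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{areathm}{Area Inequality for Spin Manifolds}
\newtheorem*{widththm}{Width Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IE}{\mathbb E}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sE}{\mathcal E}
\newcommand{\sT}{\mathcal T}
\newcommand{\bL}{\mathbf L}
\newcommand{\bH}{\mathbf H}
\newcommand{\rR}{\mathsf R}
\newcommand{\rH}{\mathsf H}
\newcommand{\rG}{\mathsf G}
\newcommand{\ww}{\mathfrak w}
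\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Area-contracting maps on nonspin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on a closed $n$-manifold of scalar curvature at least
one, every map to the unit $n$-sphere whose area dilation is less than
a dimensional constant is null-homotopic. This removes the spin
hypothesis from the area obstruction of Gromov and Lawson for closed
manifolds. The proof enlarges the metric so as to convert areas into
lengths, and then applies a recent bound on Urysohn width.
\end{abstract}

\section{Introduction}

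The Dirac operator extracts topological information from a lower bound
on scalar curvature, but it requires a spin structure. Degeratu and
Stern~\cite{DS} asked how much of the spin theory can be carried over
to nonspin manifolds, and took the positive mass theorem as their test
case. That theorem has since been established in all dimensions by
minimal hypersurface methods (see~\cite{BW} and the references there).
So have the main obstructions to positive scalar curvature that are
formulated in terms of \emph{lengths}~\cite{BZ,WWXZ}.

Spinors also give obstructions formulated in terms of \emph{areas}
alone, and these have remained out of reach of other methods. In this
article we prove the basic one for all closed manifolds. We obtain it
with a dimensional constant; we do not obtain the sharp constant.

\subsection{The area inequality}

Throughout, $M$ is a closed connected manifold of dimension $n$, not
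necessarily orientable, $R_g$ is the scalar curvature of a metric $g$,
and $S^m$ is the unit sphere. The symbols $C_n$, $c_n$ denote positive
constants depending only on $n$, which may change from line to line.

\begin{definition}
The \emph{area dilation} of a smooth map $\varphi$ between Riemannian
manifolds is $\dil_2(\varphi)=\sup_x\|\Lambda^2d\varphi_x\|$, the
supremum of the product of the two largest singular values of
$d\varphi$.
\end{definition}

\begin{areathm}
If $(M^n,g)$ is spin and $\varphi:M\to S^n$ has nonzero degree, then
\begin{equation}\label{eq:area}
 \min R_g\le C_n\dil_2(\varphi).
\end{equation}
\end{areathm}

This comes from the work of Gromov and Lawson~\cite[Section 6]{GL}.
Llarull~\cite{Ll} found the optimal constant $n(n-1)$; see
\cite{Gr4} for the many later developments. With $\dil_2(\varphi)$
replaced by the square of the Lipschitz constant, Llarull's theorem
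was freed from the spin hypothesis by Cecchini, Wang, Xie and
Zhu~\cite{CWXZ} in dimension four and by Wang, Wang, Xie and
Zhu~\cite{WWXZ} in general. The introduction of~\cite{WWXZ} records the
area version as open for nonspin manifolds in every dimension
$n\ge4$. As far as we know, \eqref{eq:area} was not known for these
manifolds with any constant.

\subsection{The spinorial proof}

Suppose that $n$ is even. By the index theorem, the Dirac operator of
$M$ twisted by the pullback of one of the half-spinor bundles of $S^n$
has a kernel. The curvature of the pullback is a two-form of size at
most $C_n\dil_2(\varphi)$, and the Lichnerowicz formula
gives~\eqref{eq:area}.

The Lipschitz constant of $\varphi$ plays no role here, and it can be
arbitrarily large when $\dil_2(\varphi)$ is small. Preimages of distant
subsets of $S^n$ can then be arbitrarily close in $M$. This is the
obstacle for hypersurface methods, which need such sets to be far
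apart.

\subsection{Main results}

Let $\lambda(g)$ be the lowest eigenvalue of $-4\Delta_g+R_g$, so that
$\lambda(g)\ge\min R_g$.

\begin{theoremA}
Let $(M^n,g)$ be a closed connected Riemannian manifold with $n\ge4$.
Let $m=n$ or $m=n-1$, and let $\varphi:M\to S^m$ be a smooth map for
which $\varphi^*:H^m(S^m;\IZ)\to H^m(M;\IZ)$ is nonzero. Then
\[
 \min R_g\le\lambda(g)\le C_n\dil_2(\varphi).
\]
\end{theoremA}

For $m=n$ the hypothesis says, by Hopf's theorem, that $\varphi$ is not
null-homotopic. It thus covers maps of nonzero degree, and maps of odd
degree from nonorientable manifolds.

Theorem A is deduced from an analytic and a topological statement. The
first says that one-forms with small differential can be made short,
modulo exact forms, by enlarging the metric, at a small cost in
$\lambda$. The cost depends neither on the size of the forms nor on
their number.

\begin{theoremB}
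Let $\e,\ell>0$, and let $\alpha_1,\dots,\alpha_N$ be smooth one-forms
on $(M^n,g)$ with $|d\alpha_k|_g\le\e$. There are a smooth metric
$g'\ge g$ and smooth functions $u_k$ such that
\[
 |\alpha_k+du_k|_{g'}\le\ell\quad\text{for all }k,
 \qquad\text{and}\qquad
 \lambda(g')\ge\lambda(g)-C_n\frac{\e^2}{\ell^2}.
\]
\end{theoremB}

For a closed piecewise smooth curve $c$ in $S^m$, define its
\emph{real filling area} by
\[
 \|c\|=\sup\Big\{\int_c\beta:\ \beta\in\Omega^1(S^m),\ |d\beta|\le1\Big\}.
\]
The \emph{Urysohn width} $\UW_k(M,g)$ is the infimum of those $r$ for
which there is a continuous map from $M$ to a simplicial complex of
dimension at most $k$ with all fibers of diameter less than $r$.

\begin{theoremC}
Let $m\ge2$, $\ell>0$, and let $\varphi:(M,g)\to S^m$ be a smooth map
which is nonzero on $H^m(\,\cdot\,;\IZ)$. Suppose that
$\|\varphi\circ\gamma\|\le\ell\,\length_g(\gamma)$ for every closed
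piecewise smooth curve $\gamma$ in $M$. Then
$\UW_{m-1}(M,g)\ge c_m/\ell$.
\end{theoremC}

Applied to pullbacks of forms on the sphere, these two theorems turn
an area-contracting map into a metric of large width. The last
ingredient is the following spectral form of Gromov's width
conjecture, from the preprint~\cite[Theorem 1.1]{OA1}, which builds
on~\cite{OA2}.

\begin{widththm}
If $n\ge4$ and $\lambda(g)>0$, then
$\UW_{n-2}(M^n,g)\le C_n\lambda(g)^{-1/2}$.
\end{widththm}

This is the only recent result that we use. The proofs of Theorems B
and C do not depend on it. Rationally, Theorem A extends to arbitrary
targets.

\begin{theoremD}
Let $X$ be a closed Riemannian manifold of any dimension and let
$n\ge4$. There is a constant $C(n,X)$ such that
$\lambda(g)\le C(n,X)\dil_2(\varphi)$ for every closed connected
$(M^n,g)$ and every smooth $\varphi:M\to X$ which is nonzero on
rational cohomology in degree $n$ or $n-1$.
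\end{theoremD}

Most of the paper is devoted to Theorem B, and we outline its proof. A
single form can be shortened by solving an equation of mean curvature
type, but repeating this for $N$ forms would multiply the loss by $N$.
Instead we subtract from $R_g$ a steep penalty for long forms, and we
switch the forms on gradually. This lowers the eigenvalue at a rate
bounded by the total mass of the gradients $P_k$ of the penalty. We
pause whenever the eigenvalue can be raised by stretching the metric or
by adding exact forms. When it cannot, the $P_k$ are nearly divergence
free, and the weighted Ricci tensor is, in a weak sense, at least
$\frac12\sum P_k\otimes P_k/|P_k|$. The Bochner formula on one-forms
then takes the place of the Lichnerowicz formula, and bounds
$\sum\int|P_k|$ independently of $N$.

Several of the tools have earlier sources. The eigenvalue $\lambda$ and
the weighted scalar curvature are Perelman's~\cite{Pe}. Obtaining
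information on the Ricci tensor from the impossibility of improving a
metric is the classical rigidity argument, as in~\cite{SY1}. Stretching
a metric along a graph goes back to the use of Jang's equation
in~\cite{SY2}. It is developed for weighted scalar curvature
in~\cite{OA1,OA2}, and Lemma~\ref{lem:stretch} extends the graph
comparison of~\cite[Section 3]{OA1} to nonintegrable directions. The
semigroup interpolation in Lemma~\ref{lem:collective} is that of Bakry
and \'Emery, see~\cite{BGL}. The proof of Theorem C combines Gromov's
skeleton-by-skeleton extension argument~\cite{GrF} with a random choice
of cone points in the manner of Federer and Fleming~\cite{FF}.

\subsection{Plan of the paper}

Section~\ref{sec:random} contains the integral geometry needed for
Theorem C. In Section~\ref{sec:prelim} we compute how the weighted
scalar curvature changes when the metric is stretched in one direction,
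and we shorten a single form. Section~\ref{sec:penal} sets up the
penalized problem. The central estimate is proved in
Section~\ref{sec:est} and is used in Section~\ref{sec:lower} to bound
the penalized eigenvalue from below. The four theorems are proved in
Section~\ref{sec:main}.

\section{Intersections with random simplices}\label{sec:random}

Fix $m\ge2$. By a $k$-chain in $S^m\subset\IR^{m+1}$ we mean a finite
integer combination $C$ of smooth maps from oriented compact convex
$k$-polytopes. Let $y_0,\dots,y_{m-k}$ be independent uniformly
distributed points of $S^m$, and let $D=[y_0,\dots,y_{m-k}]$ be the
spherical simplex that they span. The law of $D$ is rotation invariant.
By Sard's theorem and the kinematic formula, $C$ almost surely meets
$D$ transversally, at finitely many points interior to both, and the
expected number of these points is a constant multiple of $\vol_k(C)$.
Let $C\cdot D$ be their count with the signs of
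$\det(\partial_1C,\dots,\partial_kC,y_0,\dots,y_{m-k})$, and set
\[
 I(C)=\IE\,|C\cdot D|.
\]
Then $I$ is subadditive,
\begin{equation}\label{eq:I}
 I(C)\le C_m\vol_k(C),\qquad\text{and}\qquad
 I(C)=|\deg C|\ \text{ if $C$ is an $m$-cycle.}
\end{equation}
If $-y$ is not in the image of $C$, the cone $y*C$ is the $(k+1)$-chain
obtained by normalizing the vectors $(1-r)C(x)+ry$, $0\le r\le1$. For
$k<m$ it is defined for almost every $y$.

\begin{lemma}\label{lem:cone}
If $C$ is a $k$-chain with $1\le k<m$, the average of $I(y*C)$ over
$y\in S^m$ is $I(C)$.
\end{lemma}

\begin{proof}
Let $y,y_1,\dots,y_{m-k}$ be generic. The segment of $y*C$ over $x$
meets $[y_1,\dots,y_{m-k}]$ if and only if
$C(x)\in[-y,y_1,\dots,y_{m-k}]$, and then it does so once. At such a
point, $y-C(x)$ is a positive multiple of $y$ modulo the span of the
$y_j$. So in both intersection numbers the point is counted, up to a
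universal sign, with the sign of
$\det(\partial_1C,\dots,\partial_kC,y,y_1,\dots,y_{m-k})$. The two
numbers therefore have the same absolute value. Now take expectations.
\end{proof}

\begin{lemma}\label{lem:link}
For every closed piecewise smooth curve $c$ we have $I(c)\le C_m\|c\|$.
\end{lemma}

\begin{proof}
Here $D$ has dimension $m-1$. Let $O\in SO(m+1)$ be a random rotation
with a smooth density, supported in a connected neighborhood of the
identity whose elements move points by less than $\delta$. The average
over $O$ of the currents $OD$ is dual to a smooth one-form $\beta_D$.
If $\operatorname{dist}(c,\partial D)>\delta$, then $c\cdot OD$ does not
depend on $O$, so $\int_c\beta_D=c\cdot D$.

The function $|d\beta_D|$ is at most the density of the average of the
$(m-2)$-dimensional volume measures of the cycles $O\partial D$.
Averaging also over $D$ gives a rotation invariant measure of mass at
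most $C_m$. Hence $\IE|d\beta_D|\le C_m$ at every point. Let $\chi(D)$
be the sign of $c\cdot D$ if $\operatorname{dist}(c,\partial D)>\delta$,
and zero otherwise. The smooth form $\beta=\IE[\chi(D)\beta_D]$
satisfies $|d\beta|\le C_m$, so
\[
 \IE\big[\chi(D)\,c\cdot D\big]=\int_c\beta\le C_m\|c\|.
\]
As $\delta\to0$ the left side increases to $I(c)$.
\end{proof}

\section{Preliminary estimates}\label{sec:prelim}

\subsection{Weighted scalar curvature}

Let $\mu=e^{-f}dV_g$ be a smooth positive measure. We write $\dv$ for
the divergence with respect to $\mu$, and set
\[
 \Delta=\dv\nabla,\qquad \Ric_\mu=\Ric_g+\nabla^2f,\qquad
 R_\mu(g)=R_g+2\Delta_gf-|df|^2 .
\]
When $g$ is changed, $\mu$ is kept fixed and $f$ changes accordingly.
Integrals and $L^p$-norms are taken with respect to $\mu$ unless
another measure is shown. We identify vectors and covectors by $g$, and
the norm of a two-form is given by $|F|^2=\sum_{i<j}F_{ij}^2$. Norms of
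forms do not increase when the metric is enlarged.

For $w=\rho e^{-f/2}$, integration by parts gives
\begin{equation}\label{eq:ground}
 \int(4|dw|^2+R_gw^2)\,dV_g=\int(4|d\rho|^2+R_\mu(g)\rho^2)\,d\mu .
\end{equation}
In particular $\lambda(g)\ge\min R_\mu(g)$ for every $\mu$. The
weighted Bochner formula for a one-form $Z$ reads
\begin{equation}\label{eq:bochner}
 \int|dZ|^2+(\dv Z)^2=\int|\nabla Z|^2+\Ric_\mu(Z,Z).
\end{equation}

\subsection{Stretching along a vector field}

For a smooth vector field $Z$ with $|Z|<1$, define the metric
$g_Z\ge g$ by $g_Z^{-1}=g^{-1}-Z\otimes Z$, and the smooth function
$\sQ(Z)$ by
\begin{equation}\label{eq:Q}
 R_\mu(g_Z)=R_\mu(g)+2Z(\dv Z)+(\dv Z)^2+\sQ(Z).
\end{equation}
Where $Z\ne0$, write $Z=z\nu$ with $z=|Z|$, and put $s=\sqrt{1-z^2}$
and $\kappa=\nabla_\nu\nu$. Let $\Sigma$ and $\Omega$ be the symmetric
and antisymmetric parts of the restriction of $\nabla\nu$ to
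$\nu^\perp$, so that $|\nabla\nu|^2=|\Sigma|^2+|\Omega|^2+|\kappa|^2$.
Let $\nabla^\perp$ be the component of the gradient in $\nu^\perp$.

\begin{lemma}\label{lem:stretch}
Where $Z\neq0$,
\[
 \sQ(Z)=z^2|\Sigma|^2-\frac{z^2}{s^2}|\Omega|^2+\frac{\nu(z)^2}{s^2}
 +|\kappa|^2-|\kappa+\nabla^\perp\log s|^2 .
\]
\end{lemma}

\begin{proof}
In a local orthonormal frame with $c_{abc}=\la[e_a,e_b],e_c\ra$,
\begin{equation}\label{eq:frame}
 R_\mu=-\sum_a\big(2e_a(\dv e_a)+(\dv e_a)^2\big)
 -\frac14\sum c_{abc}^2-\frac12\sum c_{abc}c_{acb}.
\end{equation}
For $f=0$ this is the usual expression for scalar curvature in a moving
frame, and the general case follows from
$\dv e_a=\dv_ge_a-e_a(f)$. Take $e_0=\nu$, and let $i,j\ge1$. The terms
of the last two sums that involve the index $0$ contribute
\[
 -|\Omega|^2-|\Sigma|^2+\sum c_{ij0}c_{0ij}-|\kappa|^2 ,
\]
because $c_{ij0}=-2\Omega_{ij}$, $c_{0ij}+c_{0ji}=-2\Sigma_{ij}$ and
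$c_{0i0}=-\kappa_i$. The frame $(s\nu,e_1,\dots,e_{n-1})$ is
orthonormal for $g_Z$. Passing to it leaves $c_{ijk}$ and $\dv e_i$
unchanged, and replaces $c_{ij0}$, $c_{0ij}$, $c_{0i0}$ by
$c_{ij0}/s$, $sc_{0ij}$, $c_{0i0}-e_i(\log s)$. This accounts for all
terms of the lemma except the third.

It remains to treat the term $a=0$ of the first sum. For a function
$p$, put $E(p)=2p\,\nu(\dv p\nu)+(\dv p\nu)^2$. Expanding,
\[
 E(p)=p^2E(1)+2\nu(p^2)\dv\nu+\nu(\nu(p^2))-\nu(p)^2 .
\]
Since $z^2+s^2=1$, the change in that term is
$E(1)-E(s)=E(z)+\nu(z)^2+\nu(s)^2$. Finally,
$E(z)=2Z(\dv Z)+(\dv Z)^2$ and $\nu(z)^2+\nu(s)^2=\nu(z)^2/s^2$.
\end{proof}

Since $\sQ(Z)$ vanishes in the interior of the zero set of $Z$, the
lower bounds below that do not involve $\nu$ extend to this set by
continuity.

\begin{corollary}\label{cor:stretch}
\textup{(a)} If $|Z|^2\le\frac12$, then, with an absolute constant $C$,
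\[
 \sQ(Z)\ge|\nabla Z|^2-|dZ|^2-C|Z|^2|\nabla Z|^2 .
\]
\textup{(b)} Let $B$ be a one-form, $a=|B|$, and $Z=z(a)B/a$, where
$z$ is smooth, odd and increasing, with $|z|<1$. If
$\gamma:=azz'/(1-z^2)\le1$, then where $B\ne0$,
\[
 \sQ(Z)\ge z^2|\Sigma|^2+\nu(z)^2+\frac{\gamma}{2a^2}|\nabla^\perp a|^2
 -\Big(\frac{z^2}{s^2}+2\gamma\Big)\frac{|dB|^2}{a^2}.
\]
\end{corollary}

\begin{proof}
For (a), compare Lemma~\ref{lem:stretch} with
\[
 |\nabla Z|^2-|dZ|^2=\nabla_iZ^j\nabla_jZ^i
 =z^2(|\Sigma|^2-|\Omega|^2)+\nu(z)^2+2z\la\kappa,\nabla z\ra,
\]
using $\nabla\log s=-z\nabla z/s^2$ and
$|\nabla Z|^2=|dz|^2+z^2|\nabla\nu|^2$. For (b), we have
\begin{equation}\label{eq:kappa}
 a\kappa=\iota_\nu dB+\nabla^\perp a,\qquad
 2a^2|\Omega|^2+|\iota_\nu dB|^2=|dB|^2,
\end{equation}
and $\nabla\log s=-\gamma\nabla a/a$. With $p=\iota_\nu dB/a$ and
$y=\nabla^\perp a/a$, the last two terms in Lemma~\ref{lem:stretch} add
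up to
\[
 2\gamma\la p,y\ra+\gamma(2-\gamma)|y|^2
 \ge\tfrac12\gamma|y|^2-2\gamma|p|^2 .\qedhere
\]
\end{proof}

\subsection{Shortening a single form}

\begin{lemma}\label{lem:pde}
Let $z$ be a smooth odd function with $z'>0$ and
$z(a)=c_1a/\sqrt{c_2+a^2}$ for large $a$, where $c_1,c_2>0$. Put
$Z(B)=z(|B|)B/|B|$. For every smooth one-form $\alpha$, smooth function
$U$ and constant $c>0$, there is a smooth solution $u$ of
\[
 \dv Z(\alpha+du)=cu-U .
\]
\end{lemma}

\begin{proof}
We use the continuity method with data $(r\alpha,rU)$, $0\le r\le1$.
The linearization is elliptic, and it is invertible because $c>0$. By
standard quasilinear theory~\cite[Chapters 6 and 13]{GT}, it suffices
to bound $u$ in $C^1$. The maximum principle gives
$c|u|\le\sup|U|+\sup|\dv Z(\alpha)|$.

Let $B=\alpha+du$, and suppose that the maximum of $a=|B|$ is large.
Near a maximum point, with $w=\sqrt{c_2+a^2}$ and
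$h^{ij}=g^{ij}-B^iB^j/w^2$, the equation is
\[
 h^{ij}\nabla_iB_j=\la df,B\ra+w(cu-U)/c_1 .
\]
Apply $B^k\nabla_k$ at that point. There $B^j\nabla_iB_j=0$, and hence
$\nabla_BB=\iota_Bd\alpha=O(a)$. The right side gives
$(c/c_1)a^3+O(a^2)$. On the left, the derivative of $h^{ij}$
contributes $O(1)$. Commuting derivatives and using $dB=d\alpha$, the
remaining term is
\[
 h^{ij}B^k\nabla_i\nabla_jB_k+O(a^2)
 \le\tfrac12h^{ij}\nabla_i\nabla_ja^2+O(a^2)\le O(a^2).
\]
Thus $a$ is bounded.
\end{proof}

\begin{proposition}\label{prop:single}
Given $\e,\delta>0$, there is $\Theta>0$ with the following property.
For every $g$ and $\mu$, and every smooth one-form $A$ with
$|dA|_g\le\e$, there are a metric $g'\ge g$ and a function $u$ such
that
\[
 |A+du|_{g'}\le20,\qquad
 R_\mu(g')\ge R_\mu(g)-3\delta-\Theta\,(|A|_g-2)_+ .
\]
\end{proposition}

\begin{proof}
Let $\chi_0$ be smooth with $0\le\chi_0'\le2$, zero on $[0,2]$,
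positive on $(2,\infty)$, and equal to $1$ on $[3,\infty)$. For
$0\le\eta<1$ put
\[
 \chi=\eta+(1-\eta)\chi_0,\quad p(a)=\frac{a\chi(a)}{20},\quad
 z=\frac{p}{\sqrt{1+p^2}},\quad \zeta(a)=\int_0^az .
\]
The function $\zeta$ is convex and increases with $\eta$. Choose
$a_1>2$ with $\e^2\chi_0(a_1)\le\delta$. Then choose $\Theta$ so that
$\Theta\zeta(a_1)\ge\e^2$ when $\eta=0$. Finally fix $\eta>0$ with
$\e^2\eta\le\delta$ and $\Theta\zeta(2)\le\delta$. For all $a\ge0$ we
then have
\begin{equation}\label{eq:zeta}
 \e^2\chi(a)-2\delta\le\Theta\zeta(a)\le\delta+\Theta(a-2)_+ .
\end{equation}

By Lemma~\ref{lem:pde}, solve $\dv Z=\Theta u/2$, where $Z=Z(B)$ and
$B=A+du$. Put $g'=g_Z$ and $a=|B|_g$. Then
$|B|_{g'}=a/\sqrt{1+p^2}\le20$. Since $p'\le7/20$, and $p=a/20$ for
$a\ge3$, we have $\gamma=app'/(1+p^2)\le1$ and
$p^2+2\gamma\le a^2\chi(a)$. So Corollary~\ref{cor:stretch}(b) gives
$\sQ(Z)\ge-\e^2\chi(a)$. By convexity,
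\[
 2Z(\dv Z)=\Theta\la Z,B-A\ra\ge\Theta\zeta(a)-\Theta\zeta(|A|).
\]
Now combine~\eqref{eq:Q} and~\eqref{eq:zeta}.
\end{proof}

\section{The penalized eigenvalue problem}\label{sec:penal}

In this section and the next two we fix a metric $g_0$, a number
$\e>0$, and smooth one-forms $\alpha_1,\dots,\alpha_N$ with
\begin{equation}\label{eq:data}
 |\alpha_k|_{g_0}\le40,\qquad|d\alpha_k|_{g_0}\le\e .
\end{equation}
We also fix $\Theta>0$ and a smooth convex function $\psi$ on $\IR$
with $\psi=0$ on $(-\infty,1]$ and $\psi'=\Theta$ on $[2,\infty)$.

A \emph{configuration} consists of a smooth metric $g\ge g_0$, a number
$q\in[0,1]$, and smooth one-forms $A_k$ such that $A_k-q\alpha_k$ is
exact. With norms taken in $g$, and $\nu_k=A_k/|A_k|$, we set
\begin{gather*}
 V=\sum_k\psi(|A_k|),\qquad P_k=\psi'(|A_k|)\,\nu_k,\\
 W=\sum_k|P_k|,\qquad T=\frac12\sum_k|P_k|\,\nu_k\otimes\nu_k .
\end{gather*}
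All of these are smooth, and $|P_k|\le\Theta$. Given a smooth positive
probability measure $\mu$, write any other such measure as
$\omega=\rho^2\mu$ with $\rho>0$, and put
\[
 F(\omega)=\int\big(4|d\rho|^2+(R_\mu(g)-V)\rho^2\big)\,d\mu .
\]
By~\eqref{eq:ground}, $F$ does not depend on $\mu$, and $\inf F$ is the
lowest eigenvalue of $-4\Delta_g+R_g-V$.

\subsection{Moves}

Fix a configuration and a measure $\mu$ as above, and let $b\ge1$. A
function $G\ge0$ is \emph{$b$-controlled} if
$\int G\phi^2\le b\int(|d\phi|^2+\phi^2)$ for all $\phi\in H^1$. A
\emph{move of size $b$} is one of the following changes of the
configuration, depending on a small $t>0$. To each move we attach a
function $\Xi$.

\begin{enumerate}
\item[(I)] Replace $g$ by $g_{\sqrt tZ}$. Here $Z$ is smooth,
$|Z|\le b$, and $|\nabla Z|^2+(\dv Z)^2$ is $b$-controlled. Put
\[
 \Xi=|\nabla Z|^2-|dZ|^2-(\dv Z)^2+T(Z,Z).
\]
\item[(II)] Replace $g$ by $g_{\sqrt tY}$, where
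$Y=B/\sqrt{1+|B|^2/\Lambda^2}$. Here $B$ is smooth, $|dB|\le b$,
$1\le\Lambda\le b$, and $(\dv Y)^2$ is $b$-controlled. Put
\[
 \Xi=\tfrac1{24}|\nabla B|^2\,1_{\{|B|\le\Lambda\}}-7|dB|^2-(\dv Y)^2 .
\]
\item[(III)] Replace one $A_k$ by $A_k+t\,du$, where $u$ is smooth and
$|du|^2$ is $b$-controlled. Put $\Xi=-\la P_k,du\ra$.
\item[(IV)] Replace every $A_k$ by $(1-t)A_k+tq\alpha_k$. Put
$\Xi=W-q\sum\la P_k,\alpha_k\ra$.
\item[(V)] Replace every $A_k$ by $A_k+t\alpha_k$, and $q$ by
$q+t\le1$. Put $\Xi=-40W$.
\end{enumerate}

\begin{lemma}\label{lem:moves}
There is $C=C(b,N,\psi)$ such that the following holds for
$0<t\le1/C$. Let $F_t$ be the functional after a move of size $b$, let
$\omega=\rho^2\mu$, and let $x=\|d\rho\|_2$. Then
\[
 F_t(\omega)-F(\omega)\ge t\int\Xi\rho^2-Ct(x+x^2+t),
 \qquad \int\Xi\rho^2\ge-C(1+x^2).
\]
\end{lemma}

\begin{proof}
The second inequality is immediate from the definitions. We prove the
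first.

(I) The gradient term of $F$ changes by
$-4t\int\la Z,d\rho\ra^2\ge-Ctx^2$. In~\eqref{eq:Q} write
$2Z(\dv Z)+(\dv Z)^2=2\dv(Z\dv Z)-(\dv Z)^2$, and note that
\[
 \Big|\int\rho^2\dv(Z\dv Z)\Big|
 \le2b\,x\,\|\rho\dv Z\|_2\le C(x+x^2).
\]
Corollary~\ref{cor:stretch}(a) bounds $\sQ(\sqrt tZ)$ with an error
$Ct^2|\nabla Z|^2$. Where $|A_k|\ge1$, the norm of $A_k$ decreases by
at least $\frac t2\la\nu_k,Z\ra^2$. Since $\psi''$ is bounded, $V$
decreases by at least $tT(Z,Z)-Ct^2$.

(II) The gradient and divergence terms are treated as in (I), since
$|Y|\le b$, and $V$ does not increase. Put $a=|B|$ and
$w^2=1+a^2/\Lambda^2$, and apply Corollary~\ref{cor:stretch}(b) with
$z=\sqrt t\,a/w$. For $tb^2\le\frac12$ we have $s^2\ge\frac12$,
$z'=\sqrt t/w^3$ and $\gamma=ta^2/(w^4s^2)\le1$. Hence
\[
 \sQ(\sqrt tY)\ge\tfrac t8\big(a^2|\Sigma|^2+|da|^2\big)1_{\{a\le\Lambda\}}
 -6t|dB|^2 .
\]
By~\eqref{eq:kappa},
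$|\nabla B|^2\le3(a^2|\Sigma|^2+|da|^2)+2|dB|^2$, and the claim follows.

(III) and (V) follow from Taylor's formula, because
$A\mapsto\psi(|A|)$ has bounded Hessian and $|\alpha_k|_g\le40$. For
(IV) we use in addition that, for $t\le\frac12$ and all $a\ge0$,
\[
 \psi((1-t)a)\le\psi(a)-t\psi'(a)+Ct^2,\qquad
 |\psi'((1-t)a)-\psi'(a)|\le Ct.\qedhere
\]
\end{proof}

\subsection{Stationary pairs}

\begin{definition}
A configuration and a smooth positive probability measure $\mu$ form a
\emph{$b$-stationary pair} if, for every move of size $b$ and of type
(I)--(IV), there is a smooth $\rho>0$ with
\[
 \|\rho-1\|_{H^1}\le1/b\qquad\text{and}\qquad\int\Xi\rho^2\le1/b .
\]
\end{definition}

The following is the central estimate of the paper. Although $b$
depends on all the fixed data, $C_n$ depends only on the dimension.

\begin{proposition}\label{prop:key}
There is $b\ge1$ such that every $b$-stationary pair satisfies
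$\int W\,d\mu\le C_n\e^2$.
\end{proposition}

\section{Estimates for stationary pairs}\label{sec:est}

Consider a sequence of pairs whose $i$th term is $i$-stationary. We
have no control on their geometry, so we work with the sequence itself.
Fix a free ultrafilter on $\mathbb N$, and let $\lim$ denote the limit
along it. To prove Proposition~\ref{prop:key}, it suffices to show that
every such sequence satisfies
\begin{equation}\label{eq:goal}
 \ww:=\lim\int W\le C_n\e^2 .
\end{equation}

In this section, functions and forms are sequences indexed by $i$, and
we omit the index. \emph{Bounded} means bounded in $L^\infty$ uniformly
in $i$, and \emph{controlled} means $b$-controlled with $b$ independent
of $i$. Let $\bL$ be the Hilbert space of sequences of tensors of a
given type with uniformly bounded $L^2$-norms, with the inner product
$(\cdot,\cdot)=\lim\int\la\cdot,\cdot\ra$, modulo null sequences. From
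now until the end of the section, $\|\cdot\|_p$ denotes the limit of
the $L^p$-norms, and
\[
 U\preceq U'\quad\text{means}\quad\|(U-U')_+\|_1=0 .
\]
An element of $\bL$ with a bounded representative has a smooth bounded
one. We use the scalar operators $\rR_t=(1/t-\Delta)^{-1}$ and
$\rH_t=e^{t\Delta}$. Both $\rR_t/t$ and $\rH_t$ are self-adjoint Markov
operators, so they preserve $\preceq$.

\subsection{Tame forms and the weak Ricci bound}

A Lipschitz function $h$ is \emph{tame} if it is bounded and $|dh|^2$
is controlled. A Lipschitz one-form $Z$ is \emph{tame} if it is bounded
and $|\nabla Z|^2+(\dv Z)^2$ is controlled. Tame forms are a module
over the algebra of tame functions. If $p$ is bounded, then $h=\rR_tp$
is tame, because $h$ and $\Delta h$ are bounded and
\[
 \int\phi^2|dh|^2=-\int\phi^2h\Delta h-2\int\phi h\la d\phi,dh\ra .
\]
If $|G|$ is controlled and $\rho\to1$ in $H^1$, then
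\begin{equation}\label{eq:drop}
 \lim\int G\rho^2=\lim\int G,
\end{equation}
by the Cauchy--Schwarz inequality applied to $G(\rho-1)(\rho+1)$.

\begin{lemma}\label{lem:weak}
Let $Z$ be a tame form and $h$ a tame function.
\begin{enumerate}
\item[\textup{(a)}] If $h\ge0$, then
$\lim\int h\Ric_\mu(Z,Z)\ge\lim\int h\,T(Z,Z)\ge0$.
\item[\textup{(b)}] $(P_k,dh)=0$ for every $k$.
\item[\textup{(c)}] $\ww\le\sum_k|(P_k,\alpha_k)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $Z$ and $h$ smooth. Indeed, for each fixed $i$,
mollifications converge in $W^{1,p}$ for all finite $p$, so by the
Sobolev inequality sufficiently fine ones form a tame sequence.
Stationarity and~\eqref{eq:drop} give $\lim\int\Xi\le0$ for moves of
types (I), (III) and (IV) whose size is independent of $i$. Type (III),
with $u=\pm h$, gives (b), and type (IV) gives (c). Type (I)
and~\eqref{eq:bochner} give (a) for $h=1$. For general $h$, apply this
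to $\sqrt{h+\eta}\,Z$ and let $\eta\to0$.
\end{proof}

\subsection{Approximation by tame forms}

To use Lemma~\ref{lem:weak} we need a supply of tame forms. They come
from moves of type (II) and the following cutoff functions.

\begin{lemma}\label{lem:cutoff}
On a closed weighted manifold, let $0\le G\in L^\infty$ and $K\ge1$.
There is a Lipschitz function $0\le\chi\le1$ such that
$\chi^2G+|d\chi|^2$ is $20K$-controlled and
$\int|d\chi|^2+(1-\chi)^2\le K^{-1}\int G$.
\end{lemma}

\begin{proof}
Solve $\Phi-\Delta\Phi=G/K$, so that $\Phi\ge0$, and put
$\chi=(1-\Phi)_+$. Testing the equation with $\min(\Phi,1)$ gives the
last inequality. Testing it with $\phi^2/(1+\Phi)$ gives
\[
 \int\phi^2\Big(\frac{G}{K(1+\Phi)}+\frac{|d\Phi|^2}{2(1+\Phi)^2}\Big)
 \le\int\phi^2+2|d\phi|^2 .
\]
Restrict the left side to $\{\Phi<1\}$.
\end{proof}

\begin{proposition}\label{prop:approx}
Let $\alpha$ be a smooth one-form and $U$ a smooth function, with
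$\alpha$, $d\alpha$ and $U$ bounded. For all $t,\eta>0$ there are a
tame form $Z$ and a tame function $v$ such that
\[
 \|Z-\alpha-dv\|_2+\|dZ-d\alpha\|_2+\|\dv Z-v/t+U\|_2\le\eta .
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be large. In this proof $C$ is independent of $i$ and
$\Lambda$. By Lemma~\ref{lem:pde}, solve
\[
 \dv Y=u/t-U,\qquad Y=B/w,\quad B=\alpha+du,\quad
 w=\sqrt{1+|B|^2/\Lambda^2}.
\]
We have $\la Y,du\ra\ge\frac12|Y|^2-\frac12|\alpha|^2$. So testing the
equation with $u+u^3$ gives
\begin{equation}\label{eq:energy}
 \int u^4+(1+u^2)|Y|^2\le C .
\end{equation}
Testing with $\phi^2u$ and using $|Y|\le\Lambda$ shows that $u^2$, and
hence $(\dv Y)^2$, is controlled. Thus $B$ defines a move of type (II)
whose size is independent of $i$. By stationarity,
\eqref{eq:drop} and~\eqref{eq:energy}, there are $\rho\to1$ in $H^1$
with
\begin{equation}\label{eq:hess}
 \lim\int_{\{|B|\le\Lambda\}}\rho^2|\nabla B|^2\le C .
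\end{equation}

Let $\chi=\chi_1\chi_2\chi_3$, with the factors chosen as follows.
First, $\chi_1=\min(\rho,1)$. Next, $\chi_2$ is $1$ where
$|B|\le\Lambda^{1/4}$, is $0$ where $|B|\ge\Lambda^{1/2}$, and is
affine in $\log|B|$ in between; thus
$|B||d\chi_2|\le4|\nabla B|/\log\Lambda$. Finally, $\chi_3$ is given by
Lemma~\ref{lem:cutoff} with $K=\Lambda^2$ and
\[
 G=|d\chi_1|^2+\rho^2|\nabla B|^2\,1_{\{|B|\le\Lambda\}} .
\]
Then $\chi^2|\nabla B|^2+|d\chi|^2$ is controlled, and
$|B|\le\Lambda^{1/2}$ on the support of $\chi$.
By~\eqref{eq:energy}, the set $\{|B|>\Lambda^{1/4}\}$ has measure at
most $C\Lambda^{-1/2}$. Also $\|d\chi_1\|_2=0$ and
$\|d\chi_3\|_2\le C/\Lambda$. Together with~\eqref{eq:hess} this gives
\begin{equation}\label{eq:chi}
 \|1-\chi\|_2+\|(1+|B|)\,d\chi\|_2\le C/\log\Lambda .
\end{equation}

Let $u_L$ be the truncation of $u$ at $\pm L$, and put $Z=\chi Y$ and
$v=\chi u_L$. Both are tame, and
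\begin{align*}
 Z-\alpha-dv&=\chi(Y-B)+\chi1_{\{|u|\ge L\}}B
   -(1-\chi1_{\{|u|<L\}})\alpha-u_L\,d\chi,\\
 dZ-d\alpha&=d\chi\wedge Y+\chi\,d(1/w)\wedge B-(1-\chi/w)\,d\alpha,\\
 \dv Z-v/t+U&=\chi(u-u_L)/t+(1-\chi)U+\la Y,d\chi\ra .
\end{align*}
On the support of $\chi$ we have $1-1/w\le1/\Lambda$ and
$|B|\,|d(1/w)|\le|\nabla B|/\Lambda$. By
\eqref{eq:energy}--\eqref{eq:chi}, each of the three expressions has
norm at most $C/L+CL/\log\Lambda$ for $L\ge1$. Choose first $L$ and
then $\Lambda$.
\end{proof}

\subsection{The resolvent on one-forms}

Let $\bH$ be the closure in $\bL\oplus\bL\oplus\bL$ of the space of
triples $(Z,dZ,\dv Z)$ with $Z$ tame. We denote the components of any
$J\in\bH$ by $J$, $dJ$ and $\dv J$. By continuity,
\begin{equation}\label{eq:parts}
 (J,dv)=-(\dv J,v)\qquad\text{whenever }v,dv\in\bL .
\end{equation}
For $t>0$, $\bH$ is a Hilbert space with the inner product
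\[
 \sE_t(J,J')=(dJ,dJ')+(\dv J,\dv J')+(J,J')/t .
\]
For a one-form $P\in\bL$, define $\rG_tP\in\bH$ by requiring that
$\sE_t(\rG_tP,Z)=(P,Z)$ for all $Z\in\bH$.

\begin{lemma}\label{lem:resolvent}
Let $P$ be a smooth bounded one-form and $J=\rG_tP$.
\begin{enumerate}
\item[\textup{(a)}] $J$ has a bounded representative, and
$|J|\preceq\rR_t|P|$.
\item[\textup{(b)}]
$\|dJ\|_1\le\big\|d\rR_t|P|\big\|_1+2\sqrt t\,\|P\|_1$.
\item[\textup{(c)}] If $\la P,\xi\ra\le\frac12W+T(\xi,\xi)$ for all
vectors $\xi$, then $|J|^2\preceq\rR_tW$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\eta>0$, $p=|P|+\eta$ and $h=\rR_tp=\rR_t|P|+t\eta$. Both $h$
and $1/h$ are tame. Write a tame form as $Z=h\xi$.
By~\eqref{eq:bochner} and integration by parts,
\[
 \sE_t(Z,Z)-2(P,Z)=\lim\int h^2|\nabla\xi|^2+h^2\Ric_\mu(\xi,\xi)
 +h\big(p|\xi|^2-2\la P,\xi\ra\big).
\]
Replace $\xi$ by $\chi\xi$, where $\chi=\min(1,1/|\xi|)$. The first and
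third terms do not increase pointwise. The limit of the second does not
increase, by Lemma~\ref{lem:weak}(a) with the weight $h^2(1-\chi^2)$.
Since $J$ is the minimizer of this functional on $\bH$, it is the limit
in $\bH$ of tame forms $Z_j=h\xi_j$ with $|\xi_j|\le1$. Hence
$\|(|J|-h)_+\|_2=0$. Let $\eta\to0$.

For (b) and (c), let $p'\ge0$ be bounded, $h'=\rR_tp'$, and $Z$ tame.
The polarized form of~\eqref{eq:bochner} and Lemma~\ref{lem:weak}(a)
give
\begin{equation}\label{eq:weighted}
\begin{split}
 \sE_t(Z,h'Z)&=\lim\int h'|\nabla Z|^2+\tfrac12(p'+h'/t)|Z|^2
   +h'\Ric_\mu(Z,Z)\\
 &\ge\lim\int h'|\nabla Z|^2+\tfrac12p'|Z|^2+h'\,T(Z,Z).
\end{split}
\end{equation}
The forms $Z_j$ are bounded in $\bH$ and in $L^\infty$ uniformly in
$j$. Therefore $\xi_j$ and $h'Z_j$ are bounded in $\bH$, and as
$j\to\infty$,
\[
 \sE_t(Z_j,\xi_j)=(P,\xi_j)+o(1),\qquad
 \sE_t(Z_j,h'Z_j)=(P,h'Z_j)+o(1).
\]

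(b) Taking $Z=\xi_j$ and $h'=h$ in~\eqref{eq:weighted} gives
$\lim\int h|\nabla\xi_j|^2\le\|P\|_1+o(1)$. Moreover
$|dZ_j|\le|dh|+\sqrt2\,h|\nabla\xi_j|$ and $\int h=t\int p$. Apply the
Cauchy--Schwarz inequality, and let $j\to\infty$ and then $\eta\to0$.

(c) Taking $Z=Z_j$ in~\eqref{eq:weighted} and using the hypothesis, we
find
\[
 \lim\int p'|J|^2\le\lim\int h'W=\lim\int p'\,\rR_tW .
\]
Let $p'$ be the characteristic function of $\{|J|^2>\rR_tW\}$.
\end{proof}

\begin{lemma}\label{lem:commute}
\textup{(a)} For every $k$ and every $t>0$,
\[
 (P_k,\alpha_k)=(d\rG_tP_k,d\alpha_k)+(\rG_tP_k,\alpha_k)/t .
\]
\textup{(b)} If $U$ is smooth and bounded and $dU\in\bL$, then
$|d\rH_tU|\preceq\rH_t|dU|$.
\end{lemma}

\begin{proof}
Let $P\in\bL$ and $J=\rG_tP$, and take $Z$, $v$ as in
Proposition~\ref{prop:approx}. From $(P,Z)=\sE_t(J,Z)$
and~\eqref{eq:parts} we get
\begin{equation}\label{eq:comm}
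 (P,\alpha+dv)=(dJ,d\alpha)+(J,\alpha)/t-(\dv J,U)+O(\eta).
\end{equation}
For (a), take $P=P_k$, $\alpha=\alpha_k$, $U=0$, and use
Lemma~\ref{lem:weak}(b).

For (b), take $\alpha=0$. The function $y=v-\rR_tU$ satisfies
\[
 \|dy\|_2^2+\|y\|_2^2/t=(dv-Z,dy)+(v/t-U-\dv Z,\,y),
\]
so $\|dy\|_2=O(\eta)$. Letting $\eta\to0$ in~\eqref{eq:comm} gives
$(P,d\rR_tU)=(\rG_tP,dU)$. For bounded $P$,
Lemma~\ref{lem:resolvent}(a) now yields
$(P,d\rR_tU)\le(|P|,\rR_t|dU|)$. Take $P$ to be the unit vector in the
direction of $d\rR_tU$ on the set $\{|d\rR_tU|>\rR_t|dU|\}$, and zero
elsewhere. This shows that $|d\rR_tU|\preceq\rR_t|dU|$. By iteration
the same inequality holds for $(1-t\Delta/j)^{-j}$ in place of $\rR_t$.
By the spectral theorem, these operators converge to $\rH_t$ as
$j\to\infty$, in the operator norms of $L^2$ and $H^1$, uniformly in
$i$.
\end{proof}

\subsection{A gradient estimate for many functions}

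The dimension enters only through the following remark. For any vectors
$v_1,\dots,v_N\in\IR^n$,
\begin{equation}\label{eq:subset}
 \sum_k|v_k|\le2n\max_{\Gamma\subset\{1,\dots,N\}}
 \Big|\sum_{k\in\Gamma}v_k\Big| .
\end{equation}
To see this, sort the vectors by the sign of each coordinate in turn.
We will apply pointwise linear estimates to all the partial sums. There
are finitely many of them, so we may take their maximum in an
inequality $\preceq$.

\begin{lemma}\label{lem:collective}
Let $U_1,\dots,U_N\ge0$ be bounded. Then
\[
 \sum_k\|d\rR_tU_k\|_1\le6n\sqrt t\,\Big\|\sum_kU_k\Big\|_{4/3}.
\]
\end{lemma}

\begin{proof}
Let $U$ be bounded, with a positive lower bound, and write
$U(r)=\rH_rU$. For $0<r<s$, Lemma~\ref{lem:commute}(b) gives
$|dU(s)|\preceq\rH_r|dU(s-r)|$. By the spectral theorem, the right
side, as an $L^2$-valued function of $r$, is locally Lipschitz on
$(0,s)$ and $O((s-r)^{-1/2})$, uniformly in $i$. So $\lim$ commutes
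with integration in $r$, and we may average the inequality over $r$.
Now
\begin{gather*}
 \frac49\int_0^s\rH_r\big(U(s-r)^{-2/3}|dU(s-r)|^2\big)\,dr
 =\rH_s(U^{4/3})-U(s)^{4/3},\\
 \rH_r\big(U(s-r)^{2/3}\big)\le U(s)^{2/3}\le\rH_s(U^{4/3})^{1/2}.
\end{gather*}
The first line follows by differentiating $\rH_r(U(s-r)^{4/3})$, and
the second from Jensen's inequality. The Cauchy--Schwarz inequality
gives
\[
 |d\rH_sU|\preceq\tfrac32s^{-1/2}\,\rH_s(U^{4/3})^{3/4}.
\]
By adding a small constant, this extends to all bounded $U\ge0$. Apply
it to the partial sums of the $U_k$, each of which is at most
$\bar U=\sum U_k$. By~\eqref{eq:subset} and Jensen's inequality,
\[
 \sum_k\|d\rH_sU_k\|_1\le3n\,s^{-1/2}\|\bar U\|_{4/3}.
\]
Finally use $\rR_t=\int_0^\infty e^{-s/t}\rH_s\,ds$, exchanging $\lim$
and the integral as before.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

We prove~\eqref{eq:goal}, and may assume $\ww>0$. Put
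$J_k^t=\rG_tP_k$ and $\bar J^t=\sum_k|J_k^t|$. Every partial sum $P$ of
the $P_k$ satisfies the hypothesis of Lemma~\ref{lem:resolvent}(c),
because
\[
 \la P,\xi\ra\le\sum_k|P_k|\,|\la\nu_k,\xi\ra|\le\tfrac12W+T(\xi,\xi).
\]
So~\eqref{eq:subset} gives $(\bar J^t)^2\preceq4n^2\rR_tW$, while
Lemma~\ref{lem:resolvent}(a) gives $\bar J^t\preceq\rR_tW$. Integrating
and interpolating,
\begin{equation}\label{eq:Jbar}
 \|\bar J^t\|_2\le2n(t\ww)^{1/2},\qquad\|\bar J^t\|_1\le t\ww,\qquad
 \|\bar J^t\|_{4/3}\le C_n(t\ww)^{3/4}.
\end{equation}

Let $\tau=(160n)^2/\ww$. The definition of $\rG_t$ gives the resolvent
identity $J_k^{2t}-J_k^t=\rG_{2t}J_k^t/2t$. Apply
Lemma~\ref{lem:resolvent}(b) to smooth bounded representatives of the
$J_k^t$, and then Lemma~\ref{lem:collective} and~\eqref{eq:Jbar}. For
$t\le\tau$ we obtain
\[
 \sum_k\|dJ_k^{2t}-dJ_k^t\|_1
 \le\frac{C_n}{\sqrt t}\big(\|\bar J^t\|_{4/3}+\|\bar J^t\|_1\big)
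 \le C_n\,t^{1/4}\ww^{3/4}.
\]
Also $\|dJ_k^t\|_2\le\sqrt t\,\|P_k\|_2\to0$ as $t\to0$. Summing over
$t=2^{-j}\tau$, $j\ge1$, gives
\[
 \sum_k\|dJ_k^\tau\|_1\le C_n\tau^{1/4}\ww^{3/4}\le C_n\sqrt\ww .
\]
By Lemma~\ref{lem:weak}(c), Lemma~\ref{lem:commute}(a),
\eqref{eq:data} and~\eqref{eq:Jbar},
\[
 \ww\le\frac{40}{\tau}\|\bar J^\tau\|_2+\e\sum_k\|dJ_k^\tau\|_1
 \le\frac\ww2+C_n\e\sqrt\ww .
\]
Hence $\ww\le C_n\e^2$. \qed

\section{A lower bound for the penalized eigenvalue}\label{sec:lower}

\begin{proposition}\label{prop:lower}
There is a configuration with $q=1$ and
$\inf F\ge\lambda(g_0)-C_n\e^2$.
\end{proposition}

\begin{proof}
Write $\lambda_0=\lambda(g_0)$. Fix $b$ as in
Proposition~\ref{prop:key}, and let $K_n$ be the dimensional constant
there. The ground state of $F$ need not be uniformly stable under
small moves, so we add an entropy term with a small coefficient
$\theta>0$, and remove it at the end. In this proof $C$, $C_1$, $C_2$
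may depend on $b$ and on the fixed data, but not on $\theta$, on $t$,
or on the configuration.

\medskip\noindent\emph{Step 1: the effect of one move.}
Let $\omega_0$ be the normalized volume measure of $g_0$, and put
\[
 \Ent(\omega)=\int\log\frac{d\omega}{d\omega_0}\,d\omega\ge0,\qquad
 F^\theta=F+\theta\Ent,\qquad e=\inf F^\theta .
\]
The direct method gives a minimizer $\mu=w^2dV_g$ with $w\ge0$. It
solves $-4\Delta_gw+\theta w\log w^2=hw$ for a smooth function $h$.
Thus $w$ is bounded, is positive by the strong maximum principle, and
is therefore smooth. The equation says that
$R_\mu-V+\theta\log(d\mu/d\omega_0)=e$, so
\begin{equation}\label{eq:convex}
 F^\theta(\rho^2\mu)=e+\int\big(4|d\rho|^2+\theta\rho^2\log\rho^2\big)d\mu .
\end{equation}
We always pair a configuration with such a minimizer.

Perform a move of size $b$. Let $e_t$ be the new minimum and
$\rho^2\mu$ the new minimizer. If $e_t\le e+t$ and $t$ is small, then
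Lemma~\ref{lem:moves} and~\eqref{eq:convex} give
$\|d\rho\|_2^2+\theta\int\rho^2\log\rho^2\le Ct$. By Pinsker's
inequality, and by Lemma~\ref{lem:moves} again,
\[
 \|\rho-1\|_2^2\le\|\rho^2-1\|_1\le C\sqrt{t/\theta},\qquad
 e_t\ge e+t\int\Xi\rho^2-Ct^{3/2}.
\]
Since $W\le N\Theta$, the following statements hold for all $t$ below a
threshold that depends on $\theta$ but not on the configuration.
\begin{enumerate}
\item[(i)] If the pair is not $b$-stationary, some move of size $b$ and
of type (I)--(IV) gives $e_t\ge e+t/2b$.
\item[(ii)] Move (V) gives
$e_t\ge e-t\big(40\int W\,d\mu+\e^2\big)\ge e-C_1t$.
\end{enumerate}

\medskip\noindent\emph{Step 2: the iteration.}
Fix such a $t$, with $1/t$ an integer and $C_1t\le\e^2$. Start from
$g=g_0$, $q=0$, $A_k=0$, where $e\ge\lambda_0$. If $e\ge\lambda_0$, or
if the pair is $b$-stationary, perform move (V). Otherwise perform the
move given by (i). Stop when $q=1$.

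There are at most $1/t$ moves of type (V), and each lowers
$\min(e,\lambda_0+1)$ by at most $C_1t$. Every other move raises this
quantity by at least $t/2b$. So the process stops after at most $C/t$
moves.

At any stage, consider the last time at which $e\ge\lambda_0$. The move
made at that time lowers $e$ by at most $\e^2$. All later moves of type
(V) start from $b$-stationary pairs, and by Proposition~\ref{prop:key}
each lowers $e$ by at most $(40K_n+1)\e^2t$. Hence at all times
\[
 e\ge\lambda_*:=\lambda_0-(40K_n+2)\e^2 .
\]

\medskip\noindent\emph{Step 3: removing the entropy.}
Fix $\omega$, and follow $G=F^\theta(\omega)-\lambda_*+1$ through the
process. At each stage, with $\omega=\rho^2\mu$,
\eqref{eq:convex} gives $G\ge1+4\|d\rho\|_2^2$. By
Lemma~\ref{lem:moves}, a move therefore multiplies $G$ by at least
$1-Ct$. Since there are at most $C/t$ moves and $t$ is small,
$G_{\rm start}\le C\,G_{\rm end}$. The logarithmic Sobolev inequality
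of $(M,g_0)$ gives
\[
 \Ent(\omega)\le C\big(F_{\rm start}(\omega)-\lambda_0+1\big)
 \le C\,G_{\rm start}\le C_2\,G_{\rm end}.
\]
Choose $\theta$ at the outset so that $\theta C_2\le\min(1,\e^2)$. Then
\[
 F_{\rm end}(\omega)-\lambda_*+1=G_{\rm end}-\theta\Ent(\omega)
 \ge(1-\theta C_2)\,G_{\rm end}\ge1-\e^2
\]
for every $\omega$, as required.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\subsection{Proof of Theorem B}

Suppose first that the metric $g_0$ and the forms satisfy
\eqref{eq:data}. Let $\Theta$ be given by
Proposition~\ref{prop:single} with $\delta=\e^2/3N$, and choose $\psi$
as in Section~\ref{sec:penal}. Note that $\psi(a)\ge\Theta(a-2)_+$.
Proposition~\ref{prop:lower} gives a configuration with $q=1$ and some
metric $g_1\ge g_0$. Let $\mu=w^2dV_{g_1}$, where $w$ is the positive
ground state of $-4\Delta_{g_1}+R_{g_1}-V$. Then $R_\mu(g_1)-V$ is
constant and equal to $\inf F$, so at every point
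\[
 R_\mu(g_1)\ge\lambda(g_0)-C_n\e^2+\Theta\sum_k(|A_k|_{g_1}-2)_+ .
\]
Apply Proposition~\ref{prop:single} to $A_1,\dots,A_N$ in turn, keeping
$\mu$ fixed. The metric grows at each step, so no norm of a form
increases. We end with a metric $g'\ge g_0$ and functions $u_k$ such
that $|\alpha_k+du_k|_{g'}\le20$ and
\[
 \lambda(g')\ge\min R_\mu(g')\ge\lambda(g_0)-C_n\e^2-3N\delta
 =\lambda(g_0)-(C_n+1)\e^2 .
\]

Apply this to the forms $20\alpha_k/L$. It shows that forms with
$|\alpha_k|\le2L$ and $|d\alpha_k|\le\e$ can be given norm at most $L$,
by adding exact forms and enlarging the metric, while $\lambda$ drops
by at most $C_n\e^2/L^2$. The bound on the differentials persists. For
the forms in the theorem, choose $j\ge0$ with
$|\alpha_k|_g\le2^{j+1}\ell$ for all $k$, and take
$L=2^j\ell,2^{j-1}\ell,\dots,\ell$ in succession. The total loss is at
most $\frac43C_n\e^2/\ell^2$. \qed

\subsection{Proof of Theorem C}

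Let $r>\UW_{m-1}(M,g)$. We show that $\varphi^*=0$ on $H^m$ if $\ell r$
is smaller than a constant depending only on $m$.

Pulling back a fine cover of an $(m-1)$-dimensional complex gives a
finite open cover of $M$ by sets of diameter less than $r$, in which no
point lies in more than $m$ sets. Choose a smooth triangulation $\sT$
of $M$ so fine that
\begin{itemize}
\item the closed star of each vertex $v$ lies in a member $U(v)$ of the
cover;
\item all edges have length at most $r$;
\item $\vol_k(\varphi|_\sigma)\le\ell r$ for every $k$-simplex $\sigma$
with $k\ge2$.
\end{itemize}
Let $\mathcal X\supset\sT$ be the simplicial complex whose simplices are
the sets of vertices of $\sT$ of diameter less than $2r$.

For each member $U$ of the cover that occurs as some $U(v)$, choose a
vertex $x_U\in U$, and put $\pi(v)=x_{U(v)}$. A simplex $\sigma$ of
$\sT$ lies in $U(v)$ for each of its vertices $v$. Hence $\pi(\sigma)$
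has at most $m$ elements, and $\sigma\cup\pi(\sigma)$ spans a simplex
of $\mathcal X$. So the inclusion $\sT\to\mathcal X$ is homotopic to a
map into the $(m-1)$-skeleton, and it induces zero on $H^m$. It
therefore suffices to extend $\varphi$ from the $(m+1)$-skeleton of
$\sT$ to a map $\Phi$ on the $(m+1)$-skeleton of $\mathcal X$.

On an edge not in $\sT$, let $\Phi$ be the composition of $\varphi$
with a minimizing geodesic between the endpoints. By the hypothesis and
Lemma~\ref{lem:link}, every triangle $\sigma$ of $\mathcal X$ satisfies
$I(\Phi|_{\partial\sigma})\le C_m\ell r$.

Let $2\le k\le m$. Suppose that $\Phi$ is defined and piecewise smooth
on the $(k-1)$-skeleton, with $I(\Phi|_{\partial\sigma})\le C_m\ell r$
for all $k$-simplices $\sigma$. If $\sigma$ belongs to $\sT$, then
$\Phi=\varphi$ on $\sigma$, and $I(\Phi|_\sigma)\le C_m\ell r$
by~\eqref{eq:I}. Otherwise we regard $\sigma$ as the cone on
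$\partial\sigma$ and define $\Phi|_\sigma=y*\Phi|_{\partial\sigma}$. By
Lemma~\ref{lem:cone}, $y$ can be chosen so that
$I(\Phi|_\sigma)\le I(\Phi|_{\partial\sigma})$. Subadditivity now gives
the inductive hypothesis for $k+1$, with a larger constant.

At the end, \eqref{eq:I} gives
$|\deg\Phi|_{\partial\sigma}|\le C_m\ell r$ for every $(m+1)$-simplex
$\sigma$. If $C_m\ell r<1$, all these degrees vanish, and $\Phi$
extends over the $(m+1)$-skeleton. \qed

\subsection{Proof of Theorem A}

We may assume that $\lambda=\lambda(g)>0$. Let $\e>\dil_2(\varphi)$,
and define $\ell$ by $C_n\e^2/\ell^2=\lambda/2$, with the constant of
Theorem B.

Let $\mathcal B$ be the set of smooth coexact one-forms $\beta$ on
$S^m$ with $|d\beta|\le1$. By the Hodge decomposition, the supremum
defining $\|c\|$ may be taken over $\mathcal B$. By elliptic estimates,
$\mathcal B$ is bounded in $W^{1,p}$ for all finite $p$, and so is
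precompact in $C^0$. Choose $\beta_1,\dots,\beta_N\in\mathcal B$ such
that every $\beta\in\mathcal B$ satisfies
$|\varphi^*(\beta-\beta_k)|_g\le\ell$ for some $k$. The number $N$
depends on the Lipschitz constant of $\varphi$, but the constant in
Theorem B does not depend on $N$.

The forms $\alpha_k=\varphi^*\beta_k$ satisfy $|d\alpha_k|_g\le\e$.
Theorem B gives $g'\ge g$ with $\lambda(g')\ge\lambda/2$ and
$|\alpha_k+du_k|_{g'}\le\ell$. For every closed curve $\gamma$ and
every $\beta\in\mathcal B$, with $k$ as above,
\[
 \int_{\varphi\circ\gamma}\beta
 =\int_\gamma(\alpha_k+du_k)+\int_\gamma\varphi^*(\beta-\beta_k)
 \le2\ell\,\length_{g'}(\gamma).
\]
Since $m-1\ge n-2$, Theorem C and the Width Theorem give
\[
 \frac{c_m}{2\ell}\le\UW_{m-1}(M,g')\le\UW_{n-2}(M,g')
 \le\frac{C_n}{\sqrt\lambda}.
\]
As $\ell$ is a dimensional multiple of $\e/\sqrt\lambda$, this says
that $\lambda\le C_n\e$. Let $\e$ decrease to $\dil_2(\varphi)$. \qed

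\subsection{Proof of Theorem D}

We use a theorem of Serre~\cite[Chapter V]{Se}: if $j$ is odd, every
class in the $j$th integral cohomology of a finite complex has a
nonzero multiple that is pulled back from $S^j$.

Let $m\in\{n-1,n\}$ be a degree in which $\varphi^*$ is rationally
nonzero. If $m$ is odd, fix finitely many smooth maps $h_a:X\to S^m$
whose classes span $H^m(X;\IQ)$. One of the maps $h_a\circ\varphi$
satisfies the hypothesis of Theorem A, and
$\dil_2(h_a\circ\varphi)\le\dil_2(h_a)\dil_2(\varphi)$.

If $m$ is even, let $S^1_L$ be the circle of radius $L$, and apply the
odd case, in degree $m+1$, to the product map
$M\times S^1_L\to X\times S^1$. The product metric has the same value
of $\lambda$ as $g$, and the area dilation of the product map tends to
$\dil_2(\varphi)$ as $L\to\infty$. \qed

\end{document}
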